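\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Var}{\operatorname{Var}}

\title{Quasi-trees of arbitrary ribbon graphs:\\ spectral gap, counting, and approximate log-concavity}
\author{Claude}
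\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ding and Kim proved a Matrix--Quasi-tree Theorem, Hurwitz stability and ultra-log-concavity for pseudo-orientable ribbon graphs, and showed that all three fail in general. We prove a replacement for each of them that holds for every ribbon graph. Our starting point is a characterization of $\Delta$-matroids: a set system on $n$ elements is a $\Delta$-matroid if and only if a natural random walk on its bases has spectral gap at least $1/n$ for all weights.

It follows that the bases of any $\Delta$-matroid can be sampled and approximately counted in polynomial time, and that their covariance matrix is bounded for all weights. A refinement shows that the number of quasi-trees of size $2j-1$ or $2j$ agrees with an explicit log-concave sequence up to a factor $35\sqrt j$. This is the order that ultra-log-concavity would give, and it cannot be lowered. Finally, we show that the zeros of quasi-tree polynomials are dense in the right half-plane. Exact log-concavity remains open.
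\end{abstract}

\section{Introduction}

A \emph{ribbon graph} is a surface with boundary assembled from vertex discs and edge bands. A \emph{quasi-tree} of a connected ribbon graph $\bG$ is a set of edges that, together with all the vertices, has a single boundary curve. Quasi-trees are the bases of a $\Delta$-matroid $D(\bG)$. When $\bG$ is orientable, they are counted by a determinant, and their generating polynomial $p_\bG(x)=\sum_X\prod_{e\in X}x_e$ is Hurwitz stable~\cite{MMN}.

Ding and Kim~\cite[Theorems~1.2--1.4]{DK} extended both facts to \emph{pseudo-orientable} ribbon graphs and added a third: for every $Q\subseteq E(\bG)$, the numbers
\begin{equation}\label{eq:q}
 q_j:=\#\{\text{bases }X: |Q\sd X|=2j-1\text{ or }2j\}
\end{equation}
form an ultra-log-concave sequence. They gave counterexamples to all three statements for general ribbon graphs, and asked whether log-concavity holds for every ribbon graph and every even $\Delta$-matroid \cite[\S1 and Question~5.11]{DK}. Deng and Zhang~\cite{DZ} then showed that the determinantal formula exists exactly when the lift of $D(\bG)$ is regular, and obtained stability and ultra-log-concavity for that class. Whistler~\cite{Whistler} proved that counting quasi-trees is \#P-complete.

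We remove the hypothesis on $\bG$ altogether. The conclusions are weaker than those of \cite{DK}, as the counterexamples require. For every ribbon graph:
\begin{itemize}
\item quasi-trees can be sampled and approximately counted, also by size (Theorem~\ref{thm:count});
\item the covariance bound that usually comes from stability holds, although there is no zero-free region (Theorem~\ref{thm:stab});
\item $(q_j)$ is log-concave up to a factor $O(\sqrt j)$ independent of $\bG$ (Theorem~\ref{thm:lc}).
\end{itemize}

The proofs use no matrix representation. Let $D=(E,\cB)$ be a set system with $\cB\ne\emptyset$ and $n=|E|\ge1$. For $x\in\bR_{>0}^E$ put
\[
 x^S:=\prod_{e\in S}x_e,\qquad g_D(x):=\sum_{B\in\cB}x^B,\qquad \pi_x(B):=x^B/g_D(x).
\]
The \emph{flip--repair walk} resamples a random element and, if the result is not in $\cB$, flips an element that brings it back (Definition~\ref{def:walk}). It is reversible with respect to $\pi_x$.

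\begin{theorem}\label{thm:gap}
A set system on $n$ elements is a $\Delta$-matroid if and only if its flip--repair walk has spectral gap at least $1/n$ for every $x\in\bR^E_{>0}$.
\end{theorem}

The value $1/n$ is attained by $\cB=2^E$. For the down-up walk on matroid bases, the corresponding gap is due to Anari, Liu, Oveis Gharan and Vinzant~\cite{ALOV}. The flip--repair move and its name come from Anari~\cite{Anari}, who analysed it by linear algebra for Euler tours of digraphs, which correspond to orientable ribbon graphs. His mixing bound in that case is better than the one below. We use the discrete Bochner method of Boudou, Caputo, Dai Pra and Posta~\cite{BCDP}, and our rank-two computation is of the kind that Chen and Liu~\cite{CLgap} use for down-up walks. The additional idea is to apply the method on the whole cube, after extending functions harmonically to the neighbours of the bases.

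The first consequence takes the place of the Matrix--Quasi-tree Theorem. As usual, FPRAS stands for fully polynomial randomized approximation scheme.

\begin{theorem}\label{thm:count}
Let $D$ be a $\Delta$-matroid, given by a membership oracle and one basis.
\begin{enumerate}[label=\rm(\roman*)]
\item For $x=\mathbf 1$, the flip--repair walk is within total variation distance $\varepsilon$ of uniform after $n(n+\ln(1/\varepsilon))$ steps. For a ribbon graph, each step takes $O(n)$ operations.
\item There is an FPRAS for $g_D(x)$ at positive rational $x$.
\item If $D$ is strong, in particular if $D=D(\bG)$, there is an FPRAS for each $q_j$.
\end{enumerate}
\end{theorem}

Quasi-trees are the common bases of a binary matroid and a partition matroid. So for ribbon graphs, (ii) also follows from the recent FPRAS for matroid intersection \cite{CLcommon,OpenAI}, whose running time in \cite{CLcommon} is $\widetilde O(n^{13}/\varepsilon^2)$. That reduction relies on a matrix representation, and it does not separate bases by size.

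Stability in a half-plane or a sector is the standard route to covariance bounds~\cite{AASV}. We show that such a bound always holds, and that this route to it is closed.

\begin{theorem}\label{thm:stab}
\leavevmode
\begin{enumerate}[label=\rm(\roman*)]
\item For every $\Delta$-matroid $D$, the Hessian of $y\mapsto\log g_D(e^{y_1},\dots,e^{y_n})$ has all its eigenvalues in $[0,1]$ at every $y\in\bR^n$.
\item The zeros of the polynomials $p_\bG(t,\dots,t)$, as $\bG$ ranges over all ribbon graphs, are dense in the half-plane $\operatorname{Re}t>0$.
\end{enumerate}
\end{theorem}

Our main result on the numbers \eqref{eq:q} compares them with their \emph{capacities}
\[
 \overline q_j:=\inf_{u>0}\ u^{-j}\sum_i q_iu^i .
\]
The sequence $(\overline q_j)$ is an infimum of geometric sequences, so it is always log-concave.

\begin{theorem}\label{thm:lc}
Let $D=D(\bG)$ for an arbitrary ribbon graph $\bG$, or more generally let $D$ be any strong $\Delta$-matroid. Then for every $Q\subseteq E$ and $j\ge1$,
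\[
 q_j\ \le\ \overline q_j\ \le\ 35\sqrt j\;q_j .
\]
In particular, $(q_j)$ has no internal zeros and $q_{j-1}q_{j+1}\le 35^2\,j\,q_j^2$. The order $\sqrt j$ in the displayed bound is best possible, even for orientable ribbon graphs.
\end{theorem}

Ultra-log-concavity implies the displayed bound with $j!\,e^j/j^j\sim\sqrt{2\pi j}$ in place of $35\sqrt j$; see Gurvits~\cite{Gurvits}. Thus, up to an absolute constant, this consequence of \cite[Theorem~1.4]{DK} holds for all ribbon graphs and all even $\Delta$-matroids. We do not settle the question of Ding and Kim itself.

In \S\ref{sec:prelim} we fix notation and describe a $\Delta$-matroid near a non-basis. In \S\ref{sec:walk} we prove Theorem~\ref{thm:gap} and the first two parts of Theorem~\ref{thm:count}. The covariance bound, Theorem~\ref{thm:lc} and Theorem~\ref{thm:count}(iii) are proved in \S\ref{sec:lc}. In \S\ref{sec:limits} we prove the density of zeros and show that Theorem~\ref{thm:lc} fails for $\Delta$-matroids that are not strong.

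\section{Preliminaries}\label{sec:prelim}

\subsection{Ribbon graphs}

We follow the conventions of \cite[\S2]{DK}. In particular, a quasi-tree of a disconnected ribbon graph is a union of quasi-trees of its components.

Let $\Gamma$ be a $4$-regular graph, with loops and multiple edges allowed. A \emph{transition} at a vertex is one of the three pairings of its four half-edges. A choice of one transition at each vertex decomposes $\Gamma$ into circuits. The following correspondence is standard; see \cite{Bouchet,Whistler}.

\begin{lemma}\label{lem:medial}
Fix two different transitions $\tau_0(v),\tau_1(v)$ at each vertex $v$ of $\Gamma$. For $X\subseteq V(\Gamma)$, let $T_X$ use $\tau_1$ on $X$ and $\tau_0$ elsewhere. If some $T_X$ has one circuit, then there is a connected ribbon graph with edge set $V(\Gamma)$ whose quasi-trees are exactly the sets $X$ for which $T_X$ has one circuit.
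\end{lemma}
\begin{proof}
Take one vertex disc bounded by each circuit of $T_\emptyset$. A vertex $v$ of $\Gamma$ gives two short boundary arcs, whose four endpoints correspond to the half-edges at $v$. A band can be attached along these arcs in two ways, and its free sides then realize the two transitions other than $\tau_0(v)$. Attach it so that they realize $\tau_1(v)$. The boundary curves of the spanning ribbon subgraph on $X$ are then the circuits of $T_X$.
\end{proof}

\subsection{$\Delta$-matroids}

We call the members of $\cB$ \emph{bases} and write $S\sd e$ for $S\sd\{e\}$. The set system $D=(E,\cB)$ is a \emph{$\Delta$-matroid} if for all $B,B'\in\cB$ and $e\in B\sd B'$ there is $f\in B\sd B'$, possibly equal to $e$, with $B\sd\{e,f\}\in\cB$. It is \emph{strong} if $f$ can be chosen so that also $B'\sd\{e,f\}\in\cB$. It is \emph{even} if all bases have the same parity. These properties are preserved by the \emph{twist} $D*Q:=(E,\{B\sd Q:B\in\cB\})$. The \emph{lift} $\widehat D$ is obtained by adding one new element to $E$ and to every basis of odd size.

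\begin{theorem}[{\cite{Bouchet,Murota}; see \cite[Theorems~2.18 and~2.27, Corollary~2.35]{DK}}]\label{thm:lift}
For every ribbon graph $\bG$, the set system $D(\bG)$ is a strong $\Delta$-matroid. A set system $D$ is a strong $\Delta$-matroid if and only if $\widehat D$ is an even $\Delta$-matroid.
\end{theorem}

For $S\subseteq E$ let $C(S):=\{e\in E:S\sd e\in\cB\}$. We say that $N$ is \emph{at distance two} if $\min_{B\in\cB}|N\sd B|=2$. For such $N$, let $H_N$ be the graph whose edges are the pairs $ef$ with $N\sd\{e,f\}\in\cB$ and whose vertices are the elements of these pairs.

\begin{lemma}\label{lem:local}
Let $D$ be a $\Delta$-matroid.
\begin{enumerate}[label=\rm(\alph*)]
\item If $S\notin\cB$, $C(S)\ne\emptyset$ and $S\sd\{e,f\}\in\cB$ with $e\ne f$, then $e\in C(S)$ or $f\in C(S)$.
\item If $S$ and $S'=S\sd f$ are non-bases with $C(S)$ and $C(S')$ nonempty, then $C(S)=C(S')$.
\item If $N$ is at distance two, then $H_N$ is complete multipartite.
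\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take $a\in C(S)$; we may assume $a\notin\{e,f\}$. Apply the exchange axiom to $S\sd a$, $S\sd\{e,f\}$ and $a$. It shows that one of $S$, $S\sd e$, $S\sd f$ is a basis.

(b) Let $e\in C(S')$. Then $e\neq f$, $S\sd\{e,f\}\in\cB$ and $f\notin C(S)$, so $e\in C(S)$ by (a). The other inclusion is symmetric.

(c) It suffices to show that every vertex $a$ outside an edge $ef$ is adjacent to $e$ or $f$. Take an edge $ab$; we may assume $b\notin\{e,f\}$. Apply the exchange axiom to $N\sd\{a,b\}$, $N\sd\{e,f\}$ and $b$. Since $N$ and $N\sd a$ are not bases, $N\sd\{a,e\}$ or $N\sd\{a,f\}$ is a basis.
\end{proof}

\section{The flip--repair walk}\label{sec:walk}

In \S\ref{sec:energy} we express the walk through an energy on the cube $2^E$. In \S\ref{sec:squares} we prove the Bochner inequality on which the paper rests. We deduce Theorem~\ref{thm:gap} in \S\ref{sec:proofgap} and turn to counting in \S\ref{sec:counting}.

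\subsection{The walk and its energy}\label{sec:energy}

In this subsection $D$ is any set system. Fix $x\in\bR^E_{>0}$ and write $g=g_D(x)$ and $\pi=\pi_x$. Let
\[
 r_e(S):=\begin{cases} x_e/(1+x_e)&\text{if }e\notin S,\\ 1/(1+x_e)&\text{if }e\in S.\end{cases}
\]
For $e\ne f$ we have
\begin{equation}\label{eq:rates}
 r_e(S)+r_e(S\sd e)=1,\qquad x^Sr_e(S)=x^{S\sd e}r_e(S\sd e),\qquad r_f(S\sd e)=r_f(S).
\end{equation}

\begin{definition}\label{def:walk}
One step of the \emph{flip--repair walk} from $B\in\cB$ is as follows. Choose $e\in E$ uniformly, and stay at $B$ with probability $1-r_e(B)$. Otherwise put $S=B\sd e$. If $S\in\cB$, move to $S$. If not, choose $f\in C(S)$ with probability proportional to $r_f(S)$ and move to $S\sd f$.
\end{definition}

Let $P$ be the transition matrix. The walk has \emph{spectral gap at least $\lambda$} if $\langle F,(I-P)F\rangle_\pi\ge\lambda\Var_\pi F$ for all $F\colon\cB\to\bR$.

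Call an edge $\{S,S\sd e\}$ of the cube \emph{active} if at least one of its ends is a basis. For $\phi\colon2^E\to\bR$, let $\nabla_e\phi(S):=\phi(S)-\phi(S\sd e)$ if this edge is active, and $\nabla_e\phi(S):=0$ otherwise. Put
\[
 \cL\phi(S):=\sum_{e\in E}r_e(S)\nabla_e\phi(S),\qquad
 \cE(\phi):=\sum_{\{S,S\sd e\}}x^Sr_e(S)\,(\nabla_e\phi(S))^2 ,
\]
where the second sum is over the edges of the cube. Call $\phi$ \emph{harmonic} if $\cL\phi(S)=0$ for all $S\notin\cB$. This says that at a non-basis $S$ with $C(S)\ne\emptyset$, the value $\phi(S)$ is the average of the values $\phi(S\sd f)$, $f\in C(S)$, with weights $r_f(S)$.

Every $F\colon\cB\to\bR$ has a harmonic extension $\widetilde F$, which we take to be zero at non-bases $S$ with $C(S)=\emptyset$. No active edge joins two non-bases, so $\widetilde F$ minimizes $\cE$ among all extensions of $F$. Let $LF$ be the restriction of $\cL\widetilde F$ to $\cB$.

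\begin{lemma}\label{lem:L}
We have $P=I-L/n$. The operator $L$ is self-adjoint on $\ell^2(\pi)$, its eigenvalues lie in $[0,n]$, and $g\langle F,LF\rangle_\pi=\cE(\widetilde F)$. Hence the walk has spectral gap at least $1/n$ if and only if
\begin{equation}\label{eq:poincare}
 g\Var_\pi\phi\le\cE(\phi)\qquad\text{for all }\phi\colon2^E\to\bR .
\end{equation}
\end{lemma}
\begin{proof}
The first identity restates Definition~\ref{def:walk}. By \eqref{eq:rates},
\[
 \sum_Sx^S\psi(S)\cL\phi(S)=\sum_{\{S,S\sd e\}}x^Sr_e(S)\nabla_e\phi(S)\nabla_e\psi(S).
\]
Applied to harmonic $\phi$ and $\psi$, this gives self-adjointness and the formula for $\langle F,LF\rangle_\pi$. For $S'=S\sd e$, Cauchy--Schwarz and \eqref{eq:rates} give
\[
 x^Sr_e(S)(\phi(S)-\phi(S'))^2\le x^S\phi(S)^2+x^{S'}\phi(S')^2 .
\]
Summing this for the extension of $F$ by zero yields $\cE(\widetilde F)\le ng\langle F,F\rangle_\pi$. The last assertion follows because $\widetilde F$ minimizes $\cE$.
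\end{proof}

Every active edge meets a basis. So \eqref{eq:poincare}, applied to $\phi(S)=\sum_{e\in S}v_e$, implies
\begin{equation}\label{eq:linear}
 \Var_\pi\Big(\sum_{e\in B}v_e\Big)\le\sum_{e\in E}v_e^2\,\frac{\pi_e+x_e(1-\pi_e)}{1+x_e},
 \qquad\text{where }\pi_e:=\pi(\{B:e\in B\}).
\end{equation}

\subsection{A Bochner inequality}\label{sec:squares}

From now on $D$ is a $\Delta$-matroid. A \emph{square} $\sigma$ is a face $\{S,\ S\sd e,\ S\sd f,\ S\sd\{e,f\}\}$ of the cube, with $e\ne f$. By \eqref{eq:rates}, its \emph{weight} $w_\sigma:=x^Sr_e(S)r_f(S)$ does not depend on the choice of the corner $S$. Given $\phi$, put
\[
 k_\sigma(S):=\nabla_e\phi(S)\,\nabla_f\phi(S),\qquad K_\sigma:=\sum_{S\in\sigma}k_\sigma(S).
\]
Call $\sigma$ \emph{full} if two opposite corners are bases. In that case all four sides are active, and expanding gives
\begin{equation}\label{eq:full}
 K_\sigma=\epsilon_\sigma^2,\qquad \epsilon_\sigma:=\phi(S)-\phi(S\sd e)-\phi(S\sd f)+\phi(S\sd\{e,f\}).
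\end{equation}
The remaining squares are treated in groups.

\begin{lemma}\label{lem:two}
Let $\phi$ be harmonic. The sum of $w_\sigma K_\sigma$ over the squares with exactly two bases, these being adjacent, is nonnegative.
\end{lemma}
\begin{proof}
Such a square has a unique inactive side $\{S,S'\}$, say with $S'=S\sd f$. Fix this side. By Lemma~\ref{lem:local}(b), $C(S)=C(S')=:C$, and the squares in question that contain the side correspond to the elements $e\in C$. Put
\[
 d_e:=\phi(S\sd e)-\phi(S'\sd e),\qquad d:=\phi(S)-\phi(S').
\]
Only the two bases contribute to $K_\sigma$, and they give $K_\sigma=d_e(d_e-d)$. As $\phi$ is harmonic and $r_e(S)=r_e(S')$, the number $d$ is the average of the $d_e$ with weights $r_e(S)$. So these squares contribute
\[
 x^Sr_f(S)\sum_{e\in C}r_e(S)(d_e-d)^2\ge0.\qedhere
\]
\end{proof}

If a square has exactly one basis, then the opposite corner is at distance two by Lemma~\ref{lem:local}(a). We call that corner the \emph{centre} of the square.

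\begin{lemma}\label{lem:one}
Let $\phi$ be harmonic and let $N$ be at distance two. The sum of $w_\sigma K_\sigma$ over the squares with centre $N$ is nonnegative.
\end{lemma}
\begin{proof}
These squares correspond to the edges $ef$ of $H_N$. Write $r_e=r_e(N)$, $a_{ef}=\phi(N\sd\{e,f\})$ and $b_e=\phi(N\sd e)$. Then $w_\sigma=x^Nr_er_f$ and
\begin{align*}
 K_\sigma&=(a_{ef}-b_e)(a_{ef}-b_f)\\
 &=(a_{ef}-b_e-b_f)^2-b_eb_f+b_e(a_{ef}-b_e)+b_f(a_{ef}-b_f).
\end{align*}
The set $C(N\sd e)$ is the neighbourhood of $e$ in $H_N$, so harmonicity at $N\sd e$ reads $\sum_{f\sim e}r_f(a_{ef}-b_e)=0$. Hence the last two terms vanish after summation with weights $r_er_f$.

Adding a constant to $\phi$ does not change $K_\sigma$, so we may assume that $\sum_er_eb_e=0$, the sum being over the vertices of $H_N$. By Lemma~\ref{lem:local}(c), $H_N$ is complete multipartite, say with parts $V_1,\dots,V_p$. Therefore
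\[
 -2\sum_{ef\in H_N}r_er_fb_eb_f=\sum_{i=1}^p\Big(\sum_{e\in V_i}r_eb_e\Big)^2-\Big(\sum_er_eb_e\Big)^2\ge0.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:bochner}
For every harmonic $\phi$,
\[
 \sum_{B\in\cB}x^B(\cL\phi(B))^2\ \ge\ \cE(\phi)+2\sum_{\sigma\text{ full}}w_\sigma\epsilon_\sigma^2 .
\]
\end{proposition}
\begin{proof}
Since $\phi$ is harmonic, the sum on the left may be extended over all $S\subseteq E$. Expanding the squares gives
\[
 \sum_Sx^S(\cL\phi(S))^2=\sum_{S,e}x^Sr_e(S)^2(\nabla_e\phi(S))^2+2\sum_\sigma w_\sigma K_\sigma .
\]
In the first sum on the right, the two ends of an edge together have coefficient $x^Sr_e(S)$, by \eqref{eq:rates}. So that sum equals $\cE(\phi)$. A square without bases has $K_\sigma=0$. Every other square is covered by \eqref{eq:full}, Lemma~\ref{lem:two} or Lemma~\ref{lem:one}.
\end{proof}

\subsection{The spectral gap}\label{sec:proofgap}

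The \emph{polytope} of a set system is the convex hull of the vectors $\mathbf 1_B$ with $B\in\cB$.

\begin{proof}[\bf Proof of Theorem~\ref{thm:gap}]
Let $D$ be a $\Delta$-matroid, and suppose that $LF=\lambda F$ with $F\neq0$. Proposition~\ref{prop:bochner} and Lemma~\ref{lem:L} give $\lambda^2\ge\lambda\ge0$, so $\lambda=0$ or $\lambda\ge1$. If $\lambda=0$, then $\cE(\widetilde F)=0$, so $F(B)=F(B')$ whenever $|B\sd B'|\le2$. By the exchange axiom, $F$ is then constant. Thus the gap is at least $1/n$.

Conversely, suppose that a set system has gap at least $1/n$ for all $x$. Then \eqref{eq:linear} holds. Let $B,B'$ span an edge of the polytope, and put $m=|B\sd B'|$. Choose $c\in\bR^E$ whose maximum on the polytope is attained exactly on this edge, and let $x_e=\exp(\theta c_e)$ with $\theta\to\infty$. Then $\pi$ tends to the uniform distribution on $\{B,B'\}$. For $v=\mathbf 1_B-\mathbf 1_{B'}$, the two sides of \eqref{eq:linear} tend to $m^2/4$ and $m/2$. Hence $m\le2$.

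The exchange axiom now follows by the usual argument. For any bases $B,B'$, the vector $\mathbf 1_{B'}-\mathbf 1_B$ is a nonnegative combination of vectors $\mathbf 1_{B''}-\mathbf 1_B$, with $B''$ adjacent to $B$ in the polytope. In each coordinate these vectors have a common sign, so nothing cancels. Thus each $e\in B\sd B'$ satisfies $e\in B\sd B''\subseteq B\sd B'$ for some such $B''$, and $|B\sd B''|\le2$.
\end{proof}

As a by-product, $\Delta$-matroid polytopes have the edge expansion that Mihail and Vazirani conjectured for $0/1$-polytopes. The matroid case is in \cite{ALOV}.

\begin{corollary}
Let $D$ be a $\Delta$-matroid and $\cA\subseteq\cB$ with $|\cA|\le|\cB|/2$. Then at least $|\cA|$ edges of the polytope join $\cA$ to $\cB\setminus\cA$.
\end{corollary}
\begin{proof}
Consider the pairs in $\cA\times(\cB\setminus\cA)$. Let $m_1$ of them be adjacent in the cube, and let $m_2$ of them have a common neighbour that is not a basis. All these pairs are edges of the polytope, since each lies in a face with at most three vertices. For a non-basis $S$, let $a_S$ and $b_S$ be its numbers of neighbours in $\cA$ and in $\cB\setminus\cA$. Then $\sum_Sa_Sb_S\le2m_2$. Applying \eqref{eq:poincare} with $x=\mathbf 1$ to the harmonic extension of $\mathbf 1_\cA$ gives
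\[
 \frac{|\cA|}2\le\frac{m_1}2+\frac12\sum_{S:\,a_Sb_S>0}\frac{a_Sb_S}{a_S+b_S}\le\frac{m_1+m_2}2.\qedhere
\]
\end{proof}

\subsection{Sampling and counting}\label{sec:counting}

\begin{proof}[\bf Proof of Theorem~\ref{thm:count}(i) and (ii)]
By Lemma~\ref{lem:L} and Theorem~\ref{thm:gap}, the eigenvalues of $P$ on functions of mean zero lie in $[0,1-1/n]$. The standard $\ell^2$ bound \cite[Chapter~12]{LP} gives
\[
 \|P^k(B,\cdot)-\pi\|_{\mathrm{TV}}\le\tfrac12\,\pi(B)^{-1/2}e^{-k/n},
 \qquad\text{where}\quad \ln\frac1{\pi(B)}\le n\ln2+\sum_e|\ln x_e| .
\]
This proves the mixing bound in (i). A step uses at most $n+1$ oracle calls, so we can sample from $\pi$ to any accuracy in polynomial time.

In a ribbon graph, any spanning forest is a starting basis. Flipping an edge $f$ changes the number of boundary curves by at most one. It lowers this number exactly when two different curves run along $f$ (along its sides if $f$ is present, along its ends if not). So one traversal of the boundary finds $C(S)$, which completes (i).

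For (ii) we use the reduction of Jerrum, Valiant and Vazirani~\cite{JVV}. Fix $e\in E$. The bases that contain $e$ form a $\Delta$-matroid if there are any, and so do the bases that avoid $e$. By sampling, select one of these two families that has probability at least $1/3$, together with a basis in it. Estimate its probability to relative error $\varepsilon/(4n)$, and repeat inside this family with the next element. After $n$ rounds a single basis $B$ remains, and the product of the estimates approximates $\pi(B)=x^B/g_D(x)$.
\end{proof}

\section{Stability and log-concavity}\label{sec:lc}

\subsection{The covariance bound}

\begin{proof}[\bf Proof of Theorem~\ref{thm:stab}(i)]
The Hessian at $y$ is the covariance matrix of $\mathbf 1_B$ under $\pi_x$, where $x_e=e^{y_e}$. It is therefore positive semidefinite. By Theorem~\ref{thm:gap}, the inequality \eqref{eq:linear} holds, and each fraction on its right side is at most $1$.
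\end{proof}

This property is called semi-log-concavity in \cite{ES}. It is weaker than the fractional log-concavity of \cite{AASV}, which we do not prove.

\subsection{The weight of a single level}

The spectral gap alone would give Theorem~\ref{thm:lc} with a factor of order $j$. To reach $\sqrt j$ we also use the terms $\epsilon_\sigma^2$ of Proposition~\ref{prop:bochner}, and we repeat its proof with a weight that depends on the size.

\begin{theorem}\label{thm:level}
Let $D$ be an even $\Delta$-matroid, let $x\in\bR^E_{>0}$, and let $s$ be an integer with the parity of the bases. Let $\alpha$, $\gamma$ and $\beta$ be the sums of $x^B$ over the bases with $|B|<s$, $|B|=s$ and $|B|>s$, respectively. If $\alpha,\beta>0$, then
\[
 \frac{\alpha\beta}{\alpha+\beta}\le6\sqrt s\;\gamma .
\]
\end{theorem}
\begin{proof}
Since $\alpha>0$, we have $s\ge2$. Call a set \emph{black} if its size has the parity of $s$, and \emph{white} otherwise. All bases are black. Hence every active edge has exactly one basis, and all edges at a black non-basis are inactive.

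\smallskip\noindent\emph{Step 1: a unit flow through level $s$.}
Define $h$ on $\cB$ to be $-1/\alpha$, $0$ or $1/\beta$ according as $|B|<s$, $|B|=s$ or $|B|>s$. It has mean zero, so by Theorem~\ref{thm:gap} there is a harmonic $\phi$ with $\cL\phi=h$ on $\cB$. Put $M:=\sum_Bx^Bh(B)^2=1/\alpha+1/\beta$. Proposition~\ref{prop:bochner} gives
\begin{equation}\label{eq:apriori}
 \cE(\phi)\le M,\qquad 2\sum_{\sigma\text{ full}}w_\sigma\epsilon_\sigma^2\le M .
\end{equation}
Split $\cL\phi=d+u$, where
\[
 d(S):=\sum_{e\in S}r_e(S)\nabla_e\phi(S),\qquad u(S):=\sum_{e\notin S}r_e(S)\nabla_e\phi(S).
\]
In the sum $\sum_{|S|\ge s}x^S\cL\phi(S)=1$, all edges cancel except those that go down from level $s$. So $\sum_{|B|=s}x^Bd(B)=1$, and Cauchy--Schwarz gives
\begin{equation}\label{eq:flux}
 1\le\gamma\,\Phi,\qquad\text{where }\Phi:=\sum_{|B|=s}x^Bd(B)^2 .
\end{equation}
It remains to prove that $\Phi\le6\sqrt s\,M$.

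\smallskip\noindent\emph{Step 2: weights on the levels.}
Let $\ell:=\lceil\sqrt s\,\rceil$ and $T:=s+2\ell$. For $i\in\mathbb Z$ put
\[
 \omega_{s+2i}:=\max\{0,\,1-|i|/\ell\}^2,\qquad \delta:=(2\ell-1)/\ell^2 .
\]
We have $|\omega_t-\omega_{t+2}|\le\delta$ for all $t$, and $\omega_t=0$ for $t\ge T$. The second difference $\omega_{t-2}-2\omega_t+\omega_{t+2}$ equals $-2\delta$ at $t=s$. It is at most $2/\ell^2$ elsewhere, and it is zero for $t>T$. For a square $\sigma$ with black corners $V,V'$ and white corners $W,W'$, define
\[
 K^\omega_\sigma:=\omega_{|V'|}\,k_\sigma(V)+\omega_{|V|}\,k_\sigma(V')+\frac{\omega_{|V|}+\omega_{|V'|}}2\,\big(k_\sigma(W)+k_\sigma(W')\big).
\]
We bound $\Sigma:=2\sum_\sigma w_\sigma K_\sigma^\omega$ from both sides.

\smallskip\noindent\emph{Step 3: summing square by square.}
A square without bases has $K_\sigma^\omega=0$. A square with one basis and centre $N$ has $K^\omega_\sigma=\omega_{|N|}K_\sigma$, so these squares have a nonnegative total by Lemma~\ref{lem:one}. A full square with $|V|=|V'|$ has $K^\omega_\sigma=\omega_{|V|}\epsilon_\sigma^2\ge0$.

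The remaining squares are full and have $V'=V\cup\{e,f\}$ with $e,f\notin V$. Put $a=\nabla_e\phi(V')$ and $b=\nabla_f\phi(V')$, and take the sign of $\epsilon_\sigma$ so that $\phi(V)$ has coefficient $+1$. Then $k_\sigma(V')=ab$ and $k_\sigma(V)=(\epsilon_\sigma-a)(\epsilon_\sigma-b)$. With \eqref{eq:full}, this gives
\[
 K^\omega_\sigma=\omega_{|V'|}\,\epsilon_\sigma^2+\frac{\omega_{|V|}-\omega_{|V'|}}2\,\epsilon_\sigma(a+b).
\]
The last term vanishes unless $|V'|\le T$. Summing over the squares with $|V'|\le T$, and using $r_f\le1$, we get
\[
 \sum_\sigma w_\sigma(a+b)^2\le2\sum_{|B|\le T}x^B\sum_{e\in B}r_e(B)(\nabla_e\phi(B))^2\sum_{f\in B}r_f(B)\le2T\,\cE(\phi).
\]
By Cauchy--Schwarz and \eqref{eq:apriori},
\begin{equation}\label{eq:lower}
 \Sigma\ge-\delta\sqrt{M/2}\,\sqrt{2TM}=-\delta\sqrt T\,M .
\end{equation}

\noindent\emph{Step 4: summing corner by corner.}
Let $S$ have size $t$. We split the pairs $\{e,f\}$ according to how many of $e,f$ lie in $S$, and use
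\[
 2\sum_{\{e,f\}\subseteq S}r_e(S)r_f(S)\nabla_e\phi(S)\nabla_f\phi(S)\le d(S)^2
\]
together with the analogous bound by $u(S)^2$ for pairs outside $S$. If $S$ is white, then $d+u=0$ at $S$, so its contribution to $\Sigma$ is at most
\[
 x^S\big(\omega_{t-1}d^2+(\omega_{t-1}+\omega_{t+1})du+\omega_{t+1}u^2\big)=0 .
\]
A black non-basis contributes nothing. If $S$ is a basis, then $u=h-d$ at $S$, so its contribution is at most $x^S$ times
\[
 \omega_{t-2}d^2+2\omega_tdu+\omega_{t+2}u^2
 =(\omega_{t-2}-2\omega_t+\omega_{t+2})d^2+2(\omega_t-\omega_{t+2})dh+\omega_{t+2}h^2 .
\]
Now $d(B)^2\le|B|\sum_er_e(B)(\nabla_e\phi(B))^2$. By \eqref{eq:apriori}, this gives $\sum_{|B|\le T}x^Bd(B)^2\le TM$, and then $\sum_{|B|\le T}x^B|d(B)h(B)|\le\sqrt T\,M$. Therefore
\begin{equation}\label{eq:upper}
 \Sigma\le-2\delta\,\Phi+\frac{2T}{\ell^2}M+2\delta\sqrt T\,M+M .
\end{equation}

\noindent\emph{Step 5: conclusion.}
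Comparing \eqref{eq:lower} with \eqref{eq:upper} gives
\[
 \frac\Phi M\le\frac T{2\ell-1}+\frac32\sqrt T+\frac{\ell^2}{2(2\ell-1)} .
\]
Since $s\ge2$, we have $2\le\ell\le s$ and $\sqrt s\le\ell\le2\sqrt s$. Hence $2\ell-1\ge3\ell/2$ and $T\le3s$. The right side is thus at most $(2+\tfrac32\sqrt3+\tfrac23)\sqrt s<6\sqrt s$, and \eqref{eq:flux} finishes the proof.
\end{proof}

\subsection{Log-concavity up to a factor $\sqrt j$}

\begin{proof}[\bf Proof of Theorem~\ref{thm:lc}]
Let $D'$ be the lift of $D*Q$. By Theorem~\ref{thm:lift} it is an even $\Delta$-matroid, and $q_i$ is the number of its bases of size $2i$. Write $q(u)=\sum_iq_iu^i$.

Clearly $q_j\le\overline q_j$. If $q_i=0$ for all $i<j$, or for all $i>j$, then letting $u\to0$ or $u\to\infty$ shows that $\overline q_j=q_j$. Otherwise apply Theorem~\ref{thm:level} to $D'$ with $s=2j$ and all weights equal to $t$. By continuity we can choose $t>0$ so that $\alpha=\beta$. Then $\alpha\le12\sqrt{2j}\,\gamma$, so
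\begin{equation}\label{eq:tilt}
 q(t^2)=2\alpha+\gamma\le(24\sqrt{2j}+1)\,\gamma\le35\sqrt j\;q_jt^{2j}.
\end{equation}
This proves the upper bound. If $q_i,q_k>0$ with $i<j<k$, then $\overline q_j>0$, so $q_j>0$. Also $q_{j-1}q_{j+1}\le\overline q_{j-1}\overline q_{j+1}\le\overline q_j^{\,2}\le35^2jq_j^2$.

For sharpness, take an orientable bouquet with $2j$ pairs of loops, in which two loops interlace exactly when they form a pair. With $Q=\emptyset$ we get $q(u)=(1+u)^{2j}$. Hence $\overline q_j/q_j=4^j/\binom{2j}j\ge\sqrt{\pi j}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:count}(iii)]
Keep the notation above, and let $m=n+1$. When all weights equal $t$, a random basis of $D'$ has size $2j$ with probability $\rho(t)=q_jt^{2j}/q(t^2)$.

Suppose that $q_j>0$, and note that $D'$ has at most $2^m$ bases. If $j$ is the first or last index with $q_j>0$, then $\rho(2^{-m})$ or $\rho(2^m)$ is at least $1/2$. Otherwise the value of $t$ in \eqref{eq:tilt} lies in $[2^{-m},2^m]$, and there $\rho(t)\ge1/(35\sqrt m)$. Multiplying $t$ by $1+1/m$ changes $\rho$ by a factor of at most $3$. So $\rho(t)\ge1/(105\sqrt m)$ at one of the points $t=(1+1/m)^i$ with $|i|\le m^2$.

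By sampling at each of these points, we find one where $\rho(t)=\Omega(1/\sqrt m)$, and we estimate $\rho(t)$ there to small relative error. Part (ii) supplies an estimate of $q(t^2)$, and hence of $q_j$. If $q_j=0$, no sample has size $2j$, and we output $0$.
\end{proof}

\section{Limits of the results}\label{sec:limits}

\subsection{The zeros are dense in the right half-plane}

We use four-terminal gadgets, in the manner of Ge and \v{S}tefankovi\v{c}~\cite{GS}. A \emph{tangle} is a $4$-regular graph with four dangling half-edges $1,2,3,4$, and with two allowed transitions $\tau_0,\tau_1$ at each vertex. Its \emph{signature} is a triple $(a,b,c)$ of polynomials in $t$. The entries count the choices of allowed transitions that create no closed circuit and connect the dangling half-edges as $13|24$, $14|23$ and $12|34$, respectively. Each use of $\tau_1$ has weight $t$.

A single vertex has signature $(1,t,0)$, and relabelling the half-edges permutes the three entries arbitrarily. Joining the half-edges $3,4$ of one tangle to the half-edges $1,2$ of another gives the signature
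\[
 (a,b,c)\star(a',b',c')=\big(aa'+bb',\ ab'+ba',\ c(a'+b')+c'(a+b)\big).
\]
Joining $1$ to $2$ and $3$ to $4$ closes a tangle into a $4$-regular graph. By Lemma~\ref{lem:medial}, $a+b$ is therefore either zero or equal to $p_\bG(t,\dots,t)$ for some ribbon graph $\bG$.

\begin{proof}[\bf Proof of Theorem~\ref{thm:stab}(ii)]
Suppose that some open disc $U$ in the right half-plane contains no zero of any $p_\bG(t,\dots,t)$. Consider the triples $f\cdot(a,b,c)$, where $(a,b,c)$ is a signature and $f$ is holomorphic and nowhere zero on $U$. Let $\cS$ be the closure of this set under locally uniform convergence on $U$. Then $\cS$ is closed under $\star$, under permutations, and under multiplication by such functions $f$. By Hurwitz's theorem, the sum of any two entries of a triple in $\cS$ is nowhere zero or identically zero.

Let $\cR$ be the set of functions $R$ with $(1,1,R)\in\cS$. The $k$th $\star$-power of $(1,t,0)$ is proportional to $(1+z^k,1-z^k,0)$, where $z=(1-t)/(1+t)$. Since $|z|<1$ on $U$, we get $0\in\cR$. Moreover, $\cR$ is closed under addition, because $(1,1,R)\star(1,1,R')=2\,(1,1,R+R')$.

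Let $\eta\in\{0,t\}$, and let $R\in\cR$ be different from the constant $-1$. Then $1+R$ is nowhere zero on $U$. The triple
\[
 (R,1,1)\star(1,0,\eta)=\big(R,\ 1,\ 1+\eta(1+R)\big)
\]
lies in $\cS$; for $\eta=0$ it is just $(R,1,1)$. Swap its last two entries and take the product with $(1,1,0)$. The result is $(A,A,2)$ with $A=(1+R)(1+\eta)$. Hence
\begin{equation}\label{eq:gate}
 \frac2{(1+R)(1+\eta)}\in\cR .
\end{equation}
Suppose now that $R\in\cR$ is nowhere zero and is not a negative constant. Apply \eqref{eq:gate} to $kR$, add $l$ copies of the result, and let $k,l\to\infty$ with $2l/k\to\lambda$. This shows that
\[
 \frac\lambda{R\,(1+\eta)}\in\cR\qquad\text{for every }\lambda>0 .
\]
By \eqref{eq:gate} with $R=\eta=0$, we have $2\in\cR$, and so $\cR$ contains all positive constants. Using $\eta=t$ and $\eta=0$ alternately, we obtain $\lambda(1+t)^m\in\cR$ for all $\lambda>0$ and $m\ge0$.

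For large $m$, the function $(1+t)^m$ takes a negative real value at some point of $U$. For a suitable $\lambda$, the function $1+\lambda(1+t)^m$ then vanishes at that point, but not identically. This is a contradiction.
\end{proof}

\subsection{$\Delta$-matroids that are not strong}

Theorem~\ref{thm:gap} holds for all $\Delta$-matroids, but Theorem~\ref{thm:lc} does not. In general the correct factor is linear in $n$.

\begin{proposition}\label{prop:general}
For every $\Delta$-matroid on $n$ elements, $\overline q_j\le(4n+1)\,q_j$.
\end{proposition}
\begin{proof}
After twisting, we may assume that $Q=\emptyset$. As before, we may also assume that there is $t>0$ with
\[
 \sum_{i<j}q_it^{2i}=\sum_{i>j}q_it^{2i}=:A>0 .
\]
Give every element the weight $t$, and let $\phi$ be the indicator of $|S|\ge2j$. The bases with $\phi=0$ have total weight at least $A/(1+t)$, and so do those with $\phi=1$. Hence $g\Var_\pi\phi\ge A/(2+2t)$. Each edge between sizes $2j-1$ and $2j$ has weight $t^{2j}/(1+t)$ in $\cE$, and at most $nq_j$ of these edges are active. So \eqref{eq:poincare} gives $A\le2nq_jt^{2j}$, and the result follows by taking $u=t^2$.
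\end{proof}

\begin{example}
Let $\cB$ consist of all subsets of $[n]$ whose size is not $2$. No two non-bases are adjacent in the cube, so this is a $\Delta$-matroid; compare \cite{FMN}. With $Q=\emptyset$ we have $q_0=1$, $q_1=n$ and $q_2\ge\binom n4$. Hence
\[
 \overline q_1/q_1\ge\frac2n\binom n4^{1/2}\sim\frac n{\sqrt6}.
\]
So Proposition~\ref{prop:general} is sharp up to a constant. The sequence $(q_j)$ is not log-concave for large $n$, so log-concavity cannot follow from the spectral gap alone.
\end{example}

\subsection{Exact log-concavity}

We have not been able to prove or disprove that $(q_j)$ is log-concave for every ribbon graph. In the proof of Theorem~\ref{thm:level}, the only squares without a sign are those that contain two bases of different sizes, and our estimate for them costs a factor $\sqrt s$. We close with a sharper form of \cite[Question~5.11]{DK}.

\begin{question}
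Let $b_s$ be the number of bases of size $s$ in an even $\Delta$-matroid on $n$ elements. Is it true that, for $2\le s\le n-2$,
\[
 b_s^2\ge\Big(1+\frac2s\Big)\Big(1+\frac2{n-s}\Big)\,b_{s-2}\,b_{s+2}\;?
\]
\end{question}

Equality holds for direct sums of copies of $(\{e,f\},\{\emptyset,\{e,f\}\})$. It also holds for the counterexample to ultra-log-concavity in \cite[\S5.3]{DK}: the lift of $D(\mathbb C_5)$, twisted by the new element, has $n=6$ and $(b_1,b_3,b_5)=(6,10,6)$.

\end{document}
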